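\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bT}{\mathbb{T}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\frs}{\mathfrak{s}}
\newcommand{\HM}{\mathit{HM}}
\newcommand{\KHM}{\mathit{KHM}}
\newcommand{\HFKh}{\widehat{\mathit{HFK}}}
\newcommand{\HFh}{\widehat{\mathit{HF}}}
\newcommand{\SW}{\mathit{SW}}
\DeclareMathOperator{\rk}{rk}

\title{Concordance surgery and the Floer monodromy of a 4-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

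\begin{document}

\begin{abstract}
We construct a closed symplectic 4-manifold with fundamental group $\Z$ for which the result of a
concordance surgery determines the invertible part of the concordance map on monopole knot homology,
up to sign and conjugacy. In particular, knot surgery on this manifold determines the rank of knot
Floer homology in each Alexander grading. We also show that every non-trivial knot gives infinitely
many smooth structures as the gluing map varies, although the Seiberg--Witten invariants of all
finite covers stay the same.
\end{abstract}

\maketitle

\section{Introduction}

Let $T$ be a homologically essential torus of square zero in a smooth, closed, oriented
4-manifold~$X$ with $b_2^+(X)\ge 2$, and let $E(K)$ be the exterior of a knot $K\subset S^3$.
In the \emph{knot surgery} of Fintushel and Stern~\cite{FS98}, one forms $X_K$ by replacing $N(T)$
with $S^1\times E(K)$, so that the longitude of $K$ takes the place of the meridian of $T$.
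The effect on the Seiberg--Witten invariant is
\begin{equation}\label{eq:FS}
\SW_{X_K}=\pm\,\Delta_K\bigl(e^{2[T]}\bigr)\cdot \SW_X ;
\end{equation}
see \cite{FS98}, and \cite{MT,Tau01} for this generality. Fintushel and Stern conjectured that,
when $X$ is the K3 surface, $X_K$ remembers the knot itself. Some allowance has to be made for
mirror images~\cite{Akb}.

The Alexander polynomial can be recovered from~\eqref{eq:FS}; see Sunukjian~\cite{Sun}.
The difficulty is to recover anything else. Fintushel and Stern~\cite{FS99} separated some knots
with equal Alexander polynomials by passing to a cover of $X_K$, in a situation where the surgery
enlarges the fundamental group. If the surgery preserves the fundamental group, then every cover of
$X_K$ restricts to an abelian cover of $S^1\times E(K)$, and one meets the Alexander polynomial again.

\emph{Concordance surgery}, also due to Fintushel and Stern (see~\cite{Akb}), starts with a
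concordance $\cC\subset I\times M$ from a knot $K$ in a homology sphere $M$ to itself. Its ends close
up to a torus in $S^1\times M$, whose exterior $W_\cC$ is used in place of $S^1\times E(K)$.
We denote the result by $X_\cC$. Juh\'asz and Zemke~\cite{JZ} proved that this operation multiplies
the Ozsv\'ath--Szab\'o invariant by the graded Lefschetz number of the map that $\cC$ induces on
$\HFKh(M,K)$. Thus the known formulas see an Euler characteristic and a trace. In this paper, we show
that a closed 4-manifold can remember the Floer groups and the map themselves.

We use the monopole knot homology $\KHM(K)=\bigoplus_i \KHM(K,i)$ of Kronheimer and
Mrowka~\cite{KM10}, over a Novikov field $\Lambda$ of characteristic zero. Here $i$ is the Alexander
grading. By the work of Kutluhan, Lee, and Taubes~\cite{KLT} and of Lekili~\cite{Lek},
\begin{equation}\label{eq:KHM=HFK}
\dim_\Lambda \KHM(K,i)=\rk \HFKh(M,K,i).
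\end{equation}
A self-concordance $\cC$ induces an endomorphism $F_{\cC,i}$ of $\KHM(K,i)$, which we define in
Section~\ref{sec:KHM}. If $F$ is an endomorphism of a finite-dimensional vector space $V$, then its
\emph{invertible part} $F^\infty$ is its restriction to $\bigcap_{k} F^k(V)$. In the following
statements, the gluing map is the one specified in Section~\ref{sec:X}.

\begin{thm}\label{thm:main}
There are a closed symplectic 4-manifold $X$ with $\pi_1(X)\cong\Z$ and $b_2^+(X)\ge 2$, and a
symplectic torus $T\subset X$ of square zero, with the following properties.
\begin{enumerate}
\item\label{it:homeo} For every self-concordance $\cC$ in $I\times S^3$, the manifold $X_\cC$ is
homeomorphic to $X$.
\item\label{it:diffeo} Let $\cC$ and $\cC'$ be self-concordances of two knots in homology spheres.
If $X_\cC$ is diffeomorphic to $X_{\cC'}$, then there are $\delta,\epsilon\in\{\pm1\}$ such that
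$F^\infty_{\cC,i}$ is conjugate to $\delta F^\infty_{\cC',\epsilon i}$ for every $i\in\Z$.
\end{enumerate}
\end{thm}

It is natural that only the invertible part appears. If $\cC$ is a composite of two concordances,
then composing them in the other order gives the same 4-manifold, and the products $AB$ and $BA$ of
two linear maps need only share their invertible parts. A product concordance induces the identity,
so there nothing is lost:

\begin{cor}\label{cor:HFK}
Let $X$ and $T$ be as in Theorem~\ref{thm:main}. If $X_K$ and $X_{K'}$ are diffeomorphic, then
\[
\rk\HFKh(K,i)=\rk\HFKh(K',i)\quad\text{for every } i\in\Z .
\]
\end{cor}

For example, the knots $5_1$ and $10_{132}$ are both fibered of genus two, and they have the same
Alexander polynomial. Their knot Floer homologies have different ranks~\cite{BG}, so they give
different smooth structures on $X$.

The usual definition of $X_K$ allows any gluing map that matches the meridian of $T$ with the
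longitude $\lambda$ of $K$, and formula~\eqref{eq:FS} does not notice the choice. We show that the
choice matters. Our standard gluing sends a certain curve $m$ on $T$ to the meridian $\mu$ of $K$.
Let $X_{K,n}$ be the knot surgery in which $m$ is sent to $\mu+n\lambda$ instead.

\begin{thm}\label{thm:gluing}
Let $X$ and $T$ be as in Theorem~\ref{thm:main}, and let $K\subset S^3$ be any non-trivial knot.
\begin{enumerate}
\item The manifolds $X_{K,n}$, for $n\in\Z$, are homeomorphic to $X$. Any two are related by a
homeomorphism that preserves the Seiberg--Witten invariants of all finite covers, up to sign.
If $K$ is fibered, then they are all symplectic.
\item Infinitely many of the $X_{K,n}$ have pairwise non-diffeomorphic universal covers.
In particular, infinitely many of them are pairwise non-diffeomorphic.
\end{enumerate}
\end{thm}

Both theorems come from a surgery formula for an invariant of closed 4-manifolds with $b_1=1$.
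Cutting such a manifold $X$ along a hypersurface that generates $H_3(X)$ gives a cobordism from a
3-manifold to itself. Together with a class $\nu\in H_2(X;\R)$, this induces an endomorphism of
monopole Floer homology with local coefficients. We call its invertible part the \emph{Floer
monodromy} $\cM(X;\nu)$. It is well-defined up to sign and conjugacy, an equivalence relation that we
denote by~$\sim$. We say that $\nu$ is \emph{generic} if $\nu\cdot h\neq0$ for every non-torsion
$h\in H_2(X;\Z)$. Writing $z$ for the Novikov variable, we set
\[
\SW_X(\nu)=\sum_{\frs}\SW_X(\frs)\,z^{\langle c_1(\frs),\nu\rangle}\in\Lambda .
\]

\begin{thm}\label{thm:formula}
Let $X$ and $T$ be as in Theorem~\ref{thm:main}, and let $\cC$ be a self-concordance of a knot in a
homology sphere. For every generic $\nu\in H_2(X_\cC;\R)\cong H_2(X;\R)$, we have $\SW_X(\nu)\ne0$ and
\[
\cM(X_\cC;\nu)\ \sim\ \SW_X(\nu)\cdot\bigoplus_{i\in\Z} z^{2i\,\nu\cdot[T]}\,F^\infty_{\cC,i}.
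\]
\end{thm}

This has the shape of the formula of Juh\'asz and Zemke, with linear maps in place of their
Lefschetz numbers. We do not claim that $F_{\cC,i}$ agrees with the Heegaard Floer concordance map.
The two theories are compared only through~\eqref{eq:KHM=HFK}.

The Floer monodromy is assembled from familiar ideas. Kronheimer~\cite{Kro} used cyclic covers and
Floer homology to obtain genus bounds in products $S^1\times Y$ that the Seiberg--Witten invariant misses.
Gadgil~\cite{Gad} took limits of reduced Floer homology along an end. Lefschetz numbers on the Floer
homology of a cross-section appear in the work of Fr{\o}yshov~\cite{Fro} and of Lin, Ruberman, and
Saveliev~\cite{LRS}. Other invariants of cross-sections were studied by Levine and
Ruberman~\cite{LR} and by Levine, Lidman, and Piccirillo~\cite{LLP}. Our invariance proof is the shift
equivalence argument of Williams~\cite{Wil}. As in~\cite{JZ} and~\cite{KM10}, the computation rests on
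the fact that the twisted Floer homology of the 3-torus has rank one. The new point is that the closure
used to define $\KHM(K)$ can be made a cross-section of $X_\cC$, while the fiber sums that kill its
fundamental group act on its Floer homology by scalars.

Finally, we stress that we have not been able to treat simply-connected manifolds. The infinite cyclic
cover is essential to our argument, and we do not settle the conjecture of Fintushel and Stern for
the K3 surface. The recently announced exotic 4-spheres involve knot surgeries on null-homologous tori
(see~\cite{AP}); we make no use of them.

\subsection{Organization}
Section~\ref{sec:background} lists the properties of monopole Floer homology that we need.
We define the Floer monodromy in Section~\ref{sec:monodromy}. In Section~\ref{sec:sums}, we compute
the maps induced by fiber sums and define the concordance map. In Section~\ref{sec:surgery}, we
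construct $X$ and prove the results stated above.

\section{Background on monopole Floer homology with local coefficients}\label{sec:background}

Let $\Lambda$ be the field of formal sums $\sum_{x\in\R}n_xz^x$ with $n_x\in\Q$ whose support meets
each interval $(-\infty,c]$ in a finite set. All chains are smooth and have real coefficients.
A 1-cycle $\eta$ in a closed, connected, oriented 3-manifold $Y$ determines a local system
$\Gamma_\eta$ with fiber $\Lambda$; see \cite[Section~3.7]{KM07} and \cite[Section~2.2]{KM10}.
We write $\HM(Y;\eta)$ for the reduced monopole Floer homology with coefficients in $\Gamma_\eta$;
that is, the image of the map $j_*$ from the ``to'' group to the ``from'' group.
The following properties are due to Kronheimer and Mrowka.

\begin{enumerate}[label=(M-\arabic*),ref=M-\arabic*]
\item\label{M:finite} The space $\HM(Y;\eta)$ is a direct sum over $\mathrm{Spin}^c$ structures.
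Its dimension is finite, and is bounded independently of $\eta$. (Only finitely many
$\mathrm{Spin}^c$ structures and gradings can contribute to the image of $j_*$, and the generators
of the chain complexes do not depend on $\eta$; see \cite[Section~22]{KM07}.)

\item\label{M:maps} A connected cobordism $W$ from $Y_0$ to $Y_1$, together with a 2-chain $\nu$
satisfying $\partial\nu=\eta_1-\eta_0$, induces a map
\[
\HM(W;\nu)\colon \HM(Y_0;\eta_0)\to \HM(Y_1;\eta_1),
\]
defined up to an overall sign. These maps respect composition, and $(I\times Y,I\times\eta)$ induces
the identity. The map is a sum over the $\mathrm{Spin}^c$ structures $\frs$ on $W$. Adding a 2-cycle
$\sigma$ to $\nu$ multiplies the term of $\frs$ by $z^{\langle c_1(\frs),\sigma\rangle}$. By the
adjunction inequality, this term is zero unless $c_1(\frs)$ vanishes on every embedded torus of square
zero. Viewing $W$ as a cobordism from $-Y_1$ to $-Y_0$ gives the transposed map.
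See \cite[Sections~3 and 22--26]{KM07}.

\item\label{M:torus} If $[\eta]\neq0$ in $H_1(\bT^3;\R)$, then $j_*$ is an isomorphism and
$\HM(\bT^3;\eta)\cong\Lambda$. A compact, connected 4-manifold $N$ with boundary $\bT^3$, together
with a 2-chain $\nu$ with boundary $\eta$, has a relative invariant
$\varphi(N;\nu)\in\HM(\bT^3;\eta)$. Suppose that two such pairs glue to a closed manifold $Z$ with
$b_2^+(Z)\ge2$ and a 2-cycle $\nu$. Then their relative invariants pair to $\pm\SW_Z(\nu)$.
See \cite[Sections~3.9, 3.10, and 32]{KM07}.

\item\label{M:replace} Let $(W,\nu)$ be as in~\eqref{M:maps}, with $[\eta_0]$ and $[\eta_1]$ non-zero.
Let $N$ be a compact, codimension zero submanifold of the interior of $W$ with $\partial N\cong\bT^3$,
such that $\nu\cap\partial N$ is non-zero in $H_1(\partial N;\R)$. Then
\[
\HM(W;\nu)(x)=\pm\, G\bigl(x\otimes\varphi(N;\nu\cap N)\bigr),
\]
where the linear map $G$ depends only on the parts of $W$ and $\nu$ outside $N$.
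This is the composition law for disconnected 3-manifolds in \cite[Section~2.6]{KM10}.
\end{enumerate}

In \cite{KM10}, the 1-cycles are taken to be integral, in order to make the ``bar'' group vanish.
Over $\Lambda$, that group vanishes for every real cycle with $[\eta]\ne0$, because $\Gamma_\eta$ is
then a non-trivial local system on the torus of reducible solutions; compare \cite[Section~3.9]{KM07}.

Suppose that $R\subset Z$ and $R'\subset Z'$ are tori of square zero. We write $Z\#_RZ'$ for a fiber
sum along them. If the 2-chains $\nu$ and $\nu'$ meet $N(R)$ and $N(R')$ in $a$ times a normal disk,
then they glue to a chain $\nu\#\nu'$. When $Z$ and $Z'$ are closed, both have $b_2^+\ge2$, and $a\ne0$,
the product formula \cite{Tau01} reads
\begin{equation}\label{eq:product}
\SW_{Z\#_RZ'}(\nu\#\nu')=\pm(z^a-z^{-a})^2\,\SW_Z(\nu)\,\SW_{Z'}(\nu').
\end{equation}
Sums with the elliptic surface $E(n)$ are always taken along a regular fiber, framed by the fibration.
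The complement of this fiber is simply-connected. If $n\ge2$ and $\nu$ has intersection number $a$ with
the fiber, then $\SW_{E(n)}(\nu)=\pm(z^a-z^{-a})^{n-2}$.

\section{The Floer monodromy}\label{sec:monodromy}

Let $X$ be a closed, connected, oriented 4-manifold with $b_1(X)=1$. A \emph{cross-section} is a closed,
connected, co-oriented hypersurface $Y$ that is dual to a generator of $H^1(X;\Z)$. Cutting $X$ along
$Y$ gives a connected cobordism $W$ from $Y$ to itself. A 2-cycle $\nu$ transverse to $Y$ gives a
1-cycle $\eta=\nu\cap Y$ and a 2-chain in $W$, which we also call $\nu$.

\begin{define}
The \emph{Floer monodromy} $\cM(X;\nu)$ is the invertible part of the endomorphism $F=\HM(W;\nu)$ of
$\HM(Y;\eta)$.
\end{define}

\begin{prop}\label{prop:invariance}
Up to sign and conjugacy, $\cM(X;\nu)$ depends only on the oriented manifold~$X$ and the homology class
of $\nu$.
\end{prop}

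\begin{proof}
First fix $Y$, and suppose that $\nu'=\nu+\partial\beta$. The 2-chain $\beta\cap Y$ is a homology between
$\eta$ and~$\eta'$. Placed in $I\times Y$, it induces an isomorphism $\HM(Y;\eta)\to\HM(Y;\eta')$.
Compose this isomorphism with $\HM(W;\nu)$ on one side, and with $\HM(W;\nu')$ on the other. The two
resulting chains in $W$ differ by a boundary. Hence the two endomorphisms are conjugate up to sign,
by~\eqref{M:maps}.

Now let $Y'$ be a second cross-section dual to the same generator, with endomorphism $F'$.
Let $Y_k$ and $Y_k'$, for $k\in\Z$, be the successive lifts to the infinite cyclic cover $\widetilde X$.
Each of them separates the two ends of $\widetilde X$. By compactness, we can choose the labels and an
integer $n$ so that $Y_0'$ lies strictly between $Y_0$ and $Y_n$. Let $A$ and $B$ be the maps induced by
the regions from $Y_0$ to $Y_0'$ and from $Y_0'$ to $Y_n$, each equipped with the lift of $\nu$.
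The composition law gives
\[
BA=\pm F^n,\qquad AB=\pm (F')^n,\qquad AF=\pm F'A .
\]
In the last equation, both sides are induced by the region from $Y_0$ to $Y_1'$. It follows that $A$
restricts to an isomorphism between the domains of $F^\infty$ and $(F')^\infty$, and that it intertwines
these maps up to sign.

Finally, reversing the co-orientation of $Y$ replaces $F$ by its transpose, which is conjugate to~$F$.
\end{proof}

The size of the Floer monodromy is controlled by the cover alone.

\begin{lem}\label{lem:cover}
There is an integer $\rho(\widetilde X)$, depending only on the oriented diffeomorphism type
of~$\widetilde X$, such that $\rk\cM(X;\nu)\le\rho(\widetilde X)$ for every $\nu$.
\end{lem}

\begin{proof}
Let $\xi$ be a locally finite 2-cycle in $\widetilde X$. Consider the regions $W'\subset\widetilde X$
bounded by two disjoint, closed, connected hypersurfaces that are transverse to $\xi$, and each of which
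separates the two ends. Let $r(\xi)$ be the minimum of $\rk\HM(W';\xi\cap W')$ over all such $W'$.
By~\eqref{M:maps}, this does not depend on the order of the ends. We can take one boundary component of
$W'$ to be isotopic to $Y_0$, so $r(\xi)$ is bounded independently of $\xi$, by~\eqref{M:finite}.
Set $\rho(\widetilde X)=\max_\xi r(\xi)$.

Suppose that $\xi$ is the lift of $\nu$. Each $W'$ lies between $Y_{-k}$ and $Y_k$ for some $k$, so
$F^{2k}$ factors through the map of $W'$. Hence $r(\xi)\ge\rk F^\infty$.
\end{proof}

\section{Fiber sums and the concordance map}\label{sec:sums}

\subsection{The maps induced by fiber sums}
Let $R$ be a torus in a closed, connected, oriented 3-manifold $Y$. We also regard $R$ as the torus
$\{\frac12\}\times R$ in $I\times Y$, with the product framing.

\begin{lem}\label{lem:scalar}
Let $Z$ be a closed 4-manifold with $b_2^+(Z)\ge2$ that contains a torus of square zero. Let $\nu_0$ be a
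2-chain in $I\times Y$ with boundary in $\partial I\times Y$, and let $\nu_Z$ be a 2-cycle in $Z$. Suppose
that each meets the neighborhood of the relevant torus in $a$ times a normal disk, where $a\neq0$. Then
\[
\HM\bigl((I\times Y)\#_RZ;\,\nu_0\#\nu_Z\bigr)=\pm(z^a-z^{-a})^2\,\SW_Z(\nu_Z)\cdot\HM(I\times Y;\nu_0).
\]
\end{lem}

\begin{proof}
The two cobordisms agree outside the 3-torus $\partial N(R)$. In one of them, it is filled by the exterior
$Z^\circ$ of the torus in $Z$. In the other, it is filled by $D^2\times R$. Both chains meet
$\partial N(R)$ in $a$ times a meridian. The cycles at the ends have intersection number $\pm a$ with $R$,
so they are non-zero in homology, and \eqref{M:replace} applies. It remains to compare the relative
invariants $\varphi_Z$ and $\varphi_0$ of the two fillings, which lie in a one-dimensional vector space.

We pair both with the relative invariant of the fiber exterior in $E(2)$, equipped with $a$ times a section.
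By~\eqref{M:torus}, the value on $\varphi_0$ is the invariant of $E(2)$, which is $\pm1$. The value on
$\varphi_Z$ is the invariant of $Z\#_RE(2)$, which is $\pm(z^a-z^{-a})^2\,\SW_Z(\nu_Z)$
by~\eqref{eq:product}. So $\varphi_0\neq0$, and $\varphi_Z$ is the asserted multiple of it.
\end{proof}

The next lemma is a form of the excision theorem of \cite[Section~3]{KM10}. We include a proof because
we need to know which cobordism induces the isomorphism.

\begin{lem}\label{lem:shift}
Let $\eta$ be a 1-cycle in $Y$ with $\eta\cdot R=a\ne0$, and let $\zeta$ be a 1-cycle in $R$. There is a
2-chain $\nu$ in $V=(I\times Y)\#_RE(2)$ such that
\[
\HM(V;\nu)\colon\HM(Y;\eta)\to\HM(Y;\eta+\zeta)
\]
is an isomorphism. Over the complement of a collar of $R$ in $Y$, this chain is $I\times\eta$.
\end{lem}

\begin{proof}
After a homology supported in the collar, $\eta$ meets a smaller collar in $a$ times a transverse arc.
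Let $\sigma$ be a section of $E(2)$. The fiber exterior is simply-connected, so the copy of $\zeta$ in the
outgoing end of $V$ bounds a 2-chain $\beta$. We can choose $\beta$ to run over the collar to
$\partial N(R)$, and then into the fiber exterior. Set
\[
\nu=\bigl((I\times\eta)\#a\sigma\bigr)+\beta .
\]
Define $\nu'$ in the same way, using a chain $\beta'$ that caps off the copy of $\zeta$ in the incoming end.
Then $(V,\nu')$ is a cobordism from $(Y,\eta+\zeta)$ to $(Y,\eta)$.

The composite of these two cobordisms is $(I\times Y)\#_RE(4)$, and $\beta+\beta'$ is a cycle in the fiber
exterior of $E(4)$. By Lemma~\ref{lem:scalar},
\[
\HM(V;\nu')\circ\HM(V;\nu)=\pm(z^a-z^{-a})^4\cdot\mathrm{id}.
\]
Hence $\HM(V;\nu)$ is injective. The same argument for $\eta+\zeta$ and $-\zeta$ gives an injection in the
opposite direction, and both spaces are finite-dimensional.
\end{proof}

\subsection{Monopole knot homology and concordances}\label{sec:KHM}

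Let $c$ and $d$ be the two coordinate circles of $\bT^2$. Let $T_0$ be the complement of a small open disk
around a point $p\notin c\cup d$. Write $m$ for a further circle, and set
\[
P=m\times T_0,\qquad R_1=m\times c,\qquad R_2=m\times d .
\]
For a knot $K$ in a homology sphere $M$, let
\[
Y_K=E(K)\cup P,
\]
where $m$ is glued to the meridian of $K$, and $\partial T_0$ to the longitude. Then $H_1(Y_K)\cong H_1(P)$
is free abelian on $m$, $c$, and $d$. The group $H_2(Y_K)$ is generated by $R_1$, $R_2$, and the union $S$
of $T_0$ with a Seifert surface.

We call a 1-cycle $\eta$ in $P$ \emph{admissible} if $\eta\cdot R_1$ and $\eta\cdot R_2$ are not both zero.
By the adjunction inequality, $\HM(Y_K;\eta)$ is supported in the $\mathrm{Spin}^c$ structures $\frs_i$
whose first Chern class vanishes on $R_1$ and $R_2$ and takes the value $2i$ on $S$. The manifold $Y_K$ is
the genus one closure of \cite[Section~5.1]{KM10}, and
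\[
\KHM(K,i)=\HM(Y_K,\frs_i;d).
\]

Let $\cC$ be a self-concordance of $K$, with exterior $E(\cC)\subset I\times M$. We identify the lateral
boundary of $E(\cC)$ with $I\times\partial E(K)$, by the identity at both ends. This identification plays
the role of the decorations in~\cite{JZ}, and we regard it as part of $\cC$. For a product concordance,
we use the product identification. We obtain a cobordism
\[
U_\cC=E(\cC)\cup(I\times P)
\]
from $Y_K$ to itself. The two copies of $S$ are homologous in $U_\cC$, so $\HM(U_\cC;I\times\eta)$ preserves
the summand of each $\frs_i$. We write $F_{\cC,i}^\eta$ for its restriction to this summand.
The \emph{concordance map} is
\[
F_{\cC,i}=F_{\cC,i}^d .
\]
Compare the cobordism maps of Li~\cite{Li}.

\begin{prop}\label{prop:eta}
For each admissible $\eta$, there is a sign $\delta$ such that $F^\eta_{\cC,i}$ is conjugate to
$\delta F_{\cC,i}$ for all~$i$. Furthermore, the characteristic polynomial of $F_{\cC,i}$ has coefficients
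in $\Q\subset\Lambda$.
\end{prop}

\begin{proof}
Replacing $\eta$ by a cycle homologous to it in $P$ conjugates the maps, up to sign. Next, suppose that
$\eta\cdot R_j\neq0$, and let $(V,\nu)$ be the cobordism of Lemma~\ref{lem:shift} for a cycle $\zeta$
in~$R_j$. It contains $I\times E(K)$, and $\nu$ avoids this region. On the other hand, $U_\cC$ is a product
over $P$. So the two composites of $V$ with $U_\cC$ are diffeomorphic relative to the boundary, compatibly
with the 2-chains. The isomorphism $\HM(V;\nu)$ therefore intertwines the maps for $\eta$ and $\eta+\zeta$,
up to an overall sign.

This isomorphism also preserves $i$. Indeed, $(I\times S)\setminus N(R_j)$ shows that the two copies of $S$
in $V$ differ in homology by the torus $\partial D^2\times(S\cap R_j)$. This torus has square zero, so
\eqref{M:maps} applies.

Write $\eta=\eta_m m+\eta_c c+\eta_d d$. If $\eta_d\ne0$, then we can use $R_1$ to change $\eta_m$ and
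$\eta_c$ arbitrarily. If $\eta_c\neq0$, then we can use $R_2$ to change $\eta_m$ and $\eta_d$ arbitrarily.
These moves connect any two admissible classes, which proves the first claim.

For $r>0$, the automorphism $z^x\mapsto z^{rx}$ of $\Lambda$ carries $F^d_{\cC,i}$ to $F^{rd}_{\cC,i}$.
By the first claim, it fixes each coefficient of the characteristic polynomial up to sign.
An element of $\Lambda$ with this property for every $r>0$ is constant.
\end{proof}

\section{Concordance surgery and the Floer monodromy}\label{sec:surgery}

\subsection{The manifold $X$}\label{sec:X}

Write $\bT^4=s\times m\times\bT^2$, where $s$ is a circle that we think of as time. Choose three distinct
times $s_0$, $s_1$, $s_2$, and place $R_j$ in the slice at time $s_j$ for $j\in\{1,2\}$. Then the tori
\[
T=s\times m\times\{p\},\qquad R_1=\{s_1\}\times m\times c,\qquad R_2=\{s_2\}\times m\times d
\]
are disjoint and have square zero. Let $s^*$, $m^*$, $c^*$, $d^*$ be the coordinate 1-forms.
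All three tori are symplectic for the symplectic form
\[
m^*\wedge(s^*+c^*+d^*)+c^*\wedge d^* .
\]

Let $Z_1=E(2)$. Let $Z_2$ be the result of summing $\bT^4$ with one copy of $E(2)$ along $R_1$ and another
along $R_2$. We write $T'=s'\times m'$ for the copy of $T$ in $Z_2$. Starting with a new copy of $\bT^4$,
we define
\[
X=\bT^4\,\#_{R_1}Z_1\,\#_{R_2=T'}Z_2 .
\]
In the second sum, we identify $m$ with $s'$ and $d$ with $\pm m'$, where the sign is chosen to match the
symplectic orientations. By Gompf's theorem~\cite{Gom}, the manifolds $Z_2$ and $X$ are symplectic, and $T$
is a symplectic torus in $X$. They have $b_2^+\ge2$, since they contain the fiber exterior of $E(2)$.
The signature of $X$ is $-48$.

A \emph{rim torus} is a torus $\partial D^2\times\gamma\subset\partial N(R_j)$, where $\gamma$ is a simple
closed curve in $R_j$. We use $X$ rather than the simpler manifold $Z_2$ because of the second part of the
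following lemma.

\begin{lem}\label{lem:X}
The group $\pi_1(X\setminus N(T))$ is infinite cyclic and generated by $s$, and both $m$ and the meridian of
$T$ are trivial in it. All rim tori are null-homologous in $X$.
\end{lem}

\begin{proof}
The group $\pi_1(\bT^4\setminus N(T))$ is the product of $\Z^2=\langle s,m\rangle$ with the free group on $c$
and $d$, and the meridian of $T$ is $[c,d]$. By van Kampen's theorem, summing with $E(2)$ along $R_j$ takes
the quotient by the normal closure of $\pi_1(R_j)$. Hence $\pi_1(Z_2\setminus N(T'))$ is infinite cyclic and
generated by $s'$, while $m'$ and the meridian of $T'$ are trivial in it. In the construction of $X$, the
first sum therefore kills $m$ and $c$, and the second kills $d$. No generators or other relations are added.

Rim tori over $R_j$ correspond to classes in $H^1(R_j)$ by Poincar\'e duality. Let $w$ be a first cohomology
class of one of the three summands of $X$. Take a hypersurface dual to $w$, and remove from it the
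neighborhoods of the tori along which we sum. What remains is a null-homology of the sum of the rim tori that
correspond to the restrictions of $w$. In $H^1(R_1)\oplus H^1(R_2)$, the classes $c^*$, $d^*$, and $m^*$ of
$\bT^4$ restrict to $(c^*,0)$, $(0,d^*)$, and $(m^*,m^*)$. A generator of $H^1(Z_2)$ restricts to $(0,m^*)$.
These four elements generate the group.
\end{proof}

Given a self-concordance $\cC$, we obtain $W_\cC$ by identifying the two ends of $E(\cC)$. Its boundary is
$S^1\times\partial E(K)$. We define
\[
X_\cC=(X\setminus N(T))\cup W_\cC
\]
by matching $s$ with the $S^1$ factor, $m$ with the meridian of $K$, and the meridian of $T$ with the
longitude of $K$. We arrange that $\cC$ is a product outside a short interval of times that contains none of
$s_0$, $s_1$, $s_2$. The slice of $X_\cC$ at time $s_0$ is then $Y_K$. We orient $T$ so that $S\cdot T=1$.

The identification $\partial W_\cC\cong T\times\partial D^2$ extends to a map $W_\cC\to T\times D^2$, because
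the two coordinate classes of $T$ extend over $W_\cC$. This map is a homology equivalence. Together with the
identity on $X\setminus N(T)$, it gives a degree one homology equivalence $q\colon X_\cC\to X$, which we use
to identify the homology groups. In particular, $b_1(X_\cC)=1$, and $Y_K$ is a cross-section.

\begin{lem}\label{lem:homeo}
Suppose that $K$ normally generates $\pi_1(M)$; for example, that $M=S^3$. Then there is a homeomorphism
$X_\cC\to X$ that induces the same maps on $\pi_1$ and $\pi_2$ as $q$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:X}, we obtain $\pi_1(X_\cC)$ from $\pi_1(W_\cC)$ by killing the meridian and the longitude
of $K$. Killing the meridian gives $\pi_1(S^1\times M)$, and then killing the longitude gives $\Z$.
So $q$ is an isomorphism on $\pi_1$.

The preimage of $W_\cC$ in the universal cover is a bi-infinite union of copies of $E(\cC)$. It has the
homology of a circle, generated by the meridian. The preimage $\R\times m\times D^2$ of $N(T)$ has the same
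homology. By the Mayer--Vietoris sequence, $q$ induces a homology equivalence of universal covers. Hence it
is a homotopy equivalence, and it induces an isometry of the intersection forms over $\Z[\Z]$. Both manifolds
are smooth, so their Kirby--Siebenmann invariants vanish. By the classification of closed 4-manifolds with
infinite cyclic fundamental group \cite[Theorem~10.7A]{FQ}, \cite{StW}, the isometry is induced by a
homeomorphism.
\end{proof}

\subsection{The surgery formula}

\begin{proof}[Proof of Theorem~\ref{thm:formula}]
The Seiberg--Witten invariant of $X$ is non-zero by Taubes~\cite{Tau94}. The group $H^2(X)$ is torsion-free
and $\nu$ is generic, so distinct $\mathrm{Spin}^c$ structures contribute distinct powers of $z$ to
$\SW_X(\nu)$. Hence $\SW_X(\nu)\neq0$.

A parallel copy of $R_j$ is symplectic in $X$, so $a_j=\nu\cdot[R_j]$ is non-zero. By Lemma~\ref{lem:X}, the
class $\nu$ has intersection number zero with all rim tori. It follows that the 1-cycle
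$\nu\cap\partial N(R_j)$ is homologous in $\partial N(R_j)$ to $a_j$ times a meridian. We choose the cycle
$\nu$ so that equality holds.

Let $\bT^4_\cC$ be the result of concordance surgery on $\bT^4$ along $T$. Capping off the pieces of $\nu$ with
normal disks, we write
\[
\nu=\nu_0\#\nu_1\#\nu_2,
\]
where $\nu_0$ is a cycle in $\bT^4_\cC$, and $\nu_j$ is a cycle in $Z_j$ for $j\in\{1,2\}$.

Cutting $\bT^4_\cC$ along $Y_K$ gives $U_\cC$. Cutting $X_\cC$ along $Y_K$ gives a cobordism $W$, which is
obtained from $U_\cC$ by replacing two product regions $I\times Y_K$ with $(I\times Y_K)\#_{R_j}Z_j$.
We apply Lemma~\ref{lem:scalar} to these two regions. By the composition law,
\[
\HM(W;\nu)=\pm\prod_{j=1}^2(z^{a_j}-z^{-a_j})^2\,\SW_{Z_j}(\nu_j)\cdot\HM(U_\cC;\nu_0).
\]
Since $\SW_{\bT^4}=\pm1$, equation~\eqref{eq:product} shows that the scalar factor is $\pm\SW_X(\nu)$.

The manifold $\bT^4_\cC$ has the homology of $\bT^4$. So $\nu_0$ is homologous to $s\times\eta+\sigma$, where
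$\eta$ is a 1-cycle in $P$ and $\sigma$ is a 2-cycle in a parallel copy of $Y_K$. As in the first paragraph of
the proof of Proposition~\ref{prop:invariance}, this replacement changes $\HM(U_\cC;\nu_0)$ only by sign and
conjugacy. We have $\eta\cdot R_1=\pm a_1$, so $\eta$ is admissible. The cycle $s\times\eta$ and the tori $R_j$
have intersection number zero with $[T]$. Hence the coefficient of $[S]$ in $[\sigma]$ is $\nu\cdot[T]$, and
\[
\langle c_1(\frs_i),\sigma\rangle=2i\,\nu\cdot[T].
\]
By~\eqref{M:maps} and Proposition~\ref{prop:eta},
\[
\HM(U_\cC;\nu_0)\ \sim\ \bigoplus_i z^{2i\,\nu\cdot[T]}F^\eta_{\cC,i}
\ \sim\ \bigoplus_i z^{2i\,\nu\cdot[T]}F_{\cC,i}.
\]
The theorem follows on taking invertible parts.
\end{proof}

\subsection{Recovering the concordance map from the diffeomorphism type}

A diffeomorphism need not preserve the class $[T]$, so Theorem~\ref{thm:main} requires one more argument.

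\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part~\eqref{it:homeo} is contained in Lemma~\ref{lem:homeo}. For part~\eqref{it:diffeo}, let
$f\colon X_\cC\to X_{\cC'}$ be a diffeomorphism. It preserves orientation, because the signature is non-zero.
Write $H=H_2(X;\Z)$, and regard $g=f_*^{-1}$ as an isometry of $H$. Using Poincar\'e duality, we view the
Seiberg--Witten invariant of $X$ as a non-zero element $Q$ of the group ring $\Z[H]$. Its support is symmetric
about the origin.

Choose a generic $\nu$. Then $f_*\nu$ is also generic. The assignment $e^h\mapsto z^{\nu\cdot h}$ embeds
$\bC[H]$ in the Novikov field with complex coefficients, and we suppress this embedding from the notation.
Since $f_*\nu\cdot h=\nu\cdot g(h)$, Proposition~\ref{prop:invariance} and Theorem~\ref{thm:formula} give
\begin{equation}\label{eq:compare}
Q\cdot\bigoplus_i e^{2i[T]}\,F^\infty_{\cC,i}\ \sim\ g(Q)\cdot\bigoplus_j e^{2j\,g[T]}\,F^\infty_{\cC',j}.
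\end{equation}
There is nothing to prove if both sides act on the zero vector space, so suppose otherwise.

By Proposition~\ref{prop:eta}, the eigenvalues of $F^\infty_{\cC,i}$ and $F^\infty_{\cC',j}$ are non-zero complex
numbers. Comparing one eigenvalue on the two sides of~\eqref{eq:compare}, we find $b\in\bC^*$ and $h\in H$ with
\[
g(Q)=b\,e^{h}\,Q .
\]
The supports of $Q$ and $g(Q)$ are both symmetric about the origin, so $h=0$. The two elements have the same
multiset of coefficients, so $b=\pm1$. We can therefore cancel $Q$ and $g(Q)$ from~\eqref{eq:compare}.

After this cancellation, the eigenvalues of the $i$th summand on the left lie in $\bC^*e^{2i[T]}$, and those of
the $j$th summand on the right lie in $\bC^*e^{2j\,g[T]}$. A conjugacy preserves generalized eigenspaces.
Hence it matches the non-zero summands on the two sides bijectively, and matched indices satisfy
$i[T]=j\,g[T]$.

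If only $i=0$ occurs, then only $j=0$ occurs, and we take $\epsilon=1$. Otherwise, $[T]$ and $g[T]$ are
proportional. The class $[T]$ is primitive because $S\cdot T=1$, so $g[T]=\epsilon[T]$ for some
$\epsilon\in\{\pm1\}$, and matched indices satisfy $j=\epsilon i$. In both cases, $F^\infty_{\cC,i}$ is conjugate
to $\delta F^\infty_{\cC',\epsilon i}$ for all~$i$, with a single sign $\delta$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:HFK}]
For the product concordance of $K$, the map $F^\infty_{\cC,i}$ is the identity of $\KHM(K,i)$, up to sign.
Theorem~\ref{thm:main} and equation~\eqref{eq:KHM=HFK} give $\rk\HFKh(K,i)=\rk\HFKh(K',\epsilon i)$.
These ranks are symmetric under $i\mapsto-i$; see~\cite{OS04}.
\end{proof}

\subsection{Changing the gluing map}

\begin{proof}[Proof of Theorem~\ref{thm:gluing}]
Let $M_n=S^3_{1/n}(K)$, and let $K_n\subset M_n$ be the core of the surgery. Its exterior is $E(K)$, its
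meridian is $\mu+n\lambda$, and its longitude is $\lambda$. So $X_{K,n}$ is the result of surgery along the
product concordance of $K_n$, with the gluing of Section~\ref{sec:X}. Killing $K_n$ in $\pi_1(M_n)$ kills the
whole peripheral subgroup of $\pi_1(E(K))$, and hence gives the trivial group. By Lemma~\ref{lem:homeo}, there
is a homeomorphism $X_{K,n}\to X$ that agrees with $q$ on $\pi_1$ and $\pi_2$.

The $k$-fold cover of $X_{K,n}$ is a knot surgery with $K$ on the $k$-fold cover of $X$, along the preimage of
$T$. This preimage is a single essential torus. By~\eqref{eq:FS}, the Seiberg--Witten invariant of the cover is
independent of $n$, when we identify homology groups using the lift of $q$. The second homology of each cover is
generated by spheres, so the lift of our homeomorphism induces the same identification. This proves the claim
about finite covers.

If $K$ is fibered, then $S^1\times S^3_0(K)$ is symplectic, and the product of $S^1$ with the core of the
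0-surgery is a symplectic torus of square zero; see~\cite{FS98}. The manifolds $X_{K,n}$ are fiber sums with $X$
along this torus, for different identifications of the normal bundles. They are all symplectic by~\cite{Gom}.

For the second part, let $\widetilde X_{K,n}$ be the universal cover of $X_{K,n}$, and choose a generic $\nu$.
Lemma~\ref{lem:cover}, Theorem~\ref{thm:formula}, and equation~\eqref{eq:KHM=HFK} give
\[
\rho(\widetilde X_{K,n})\ \ge\ \rk\cM(X_{K,n};\nu)\ =\ \rk\HFKh(M_n,K_n)\ \ge\ \rk\HFh(M_n).
\]
The last inequality comes from the spectral sequence of~\cite{OS04}. As $K$ is non-trivial, the rank formula for
rational surgeries \cite[Section~9]{OS11} shows that $\rk\HFh(M_n)\to\infty$ as $|n|\to\infty$. Hence each
oriented diffeomorphism type occurs only finitely often among the $\widetilde X_{K,n}$. A connected manifold has
at most two orientations, so the same holds for unoriented diffeomorphism types.
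\end{proof}

\end{document}
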